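\documentclass[12pt,reqno]{amsart}
\usepackage{hyperref}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\C{\mathbb C}
\def\Om{\Omega}
\def\phi{\varphi}
\def\Re{\operatorname{Re}}
\def\ord{\operatorname{ord}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}

\begin{document}
\title[Peak functions on domains of finite type]{Existence and non-existence of holomorphic peak functions on pseudoconvex domains of finite type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A smooth pseudoconvex domain $\Om\subset\subset\C^n$ of finite type has H\"older plurisubharmonic peak functions, which serve as barriers for the complex Monge-Amp\`ere equation. We decide in which dimensions it must also have holomorphic ones. For $n=3$, every point of finite type has a H\"older continuous holomorphic peak function. For each $n\ge4$ we give a domain with polynomial defining function, strongly pseudoconvex but for one point of finite type, which has no holomorphic peak function at that point, not even a local one. This domain is not Carath\'eodory complete.

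\noindent
MSC: 32T40, 32T25, 32F45, 32U05
\end{abstract}
\maketitle

\section{Introduction}
Let $\Om=\{r<0\}\subset\subset\C^n$ be a $C^\infty$-smooth pseudoconvex domain. A peak function at $p\in b\Om$ is a solution of
\begin{equation}\label{1.1}
\begin{cases}
F\in\mathcal O(\Om)\cap C^0(\bar\Om),\\
F(p)=1,\quad |F|<1\ \text{ on }\bar\Om\setminus\{p\}.
\end{cases}
\end{equation}
We study this problem at points of finite type in the sense of D'Angelo \cite{D93}. This means that, for some integer $T$,
\begin{equation}\label{1.2}
\ord(r\circ\gamma)\le T\ord\gamma
\end{equation}
for every \emph{arc} at $p$, that is, every non-constant holomorphic germ $\gamma:(\C,0)\to(\C^n,p)$.

The plurisubharmonic version of \eqref{1.1} is well understood. On a domain of finite type, the weights of Catlin \cite{C87} lead to a H\"older defining function $\rho$ with $i\partial\bar\partial\rho\ge\mathrm{Id}$, and $\rho-|z-p|^2$ is then a plurisubharmonic barrier at $p$. From such barriers Li \cite{L04}, Ha and Khanh \cite{HK15}, and Baracco, Khanh, Pinton and Zampieri \cite{BKPZ} derive H\"older estimates for the Monge-Amp\`ere equation. At a strongly pseudoconvex point the Levi polynomial gives a barrier which is the real part of a holomorphic function. Whether finite type suffices for this is a problem which goes back to the 1970s; see the survey of Noell \cite{N08}.

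Kohn and Nirenberg show in \cite{KN73} that a peak function cannot in general be holomorphic across $p$. Nevertheless, Bedford and Forn\ae ss \cite{BF78} solve \eqref{1.1} at every point of finite type in $\C^2$; other proofs are due to Forn\ae ss and Sibony \cite{FS89} and to Forn\ae ss and McNeal \cite{FM94}. In higher dimension, Noell \cite{N93}, Diederich and Herbort \cite{DH94} and Yu \cite{Y94} treat points whose weighted homogeneous model is again of finite type. Beyond this class, the related problem of bumping in $\C^3$ is studied by Bharali and Stens\o nes \cite{BS09}, and bumping is applied to $\bar\partial$ by Grundmeier, Simon and Stens\o nes \cite{GSS22}. On the negative side, Yu \cite{Y97} finds a B-regular domain with no peak function at a point of infinite type, and Du \cite{Du26} has recently shown that bounded solvability of $\bar\partial$ can fail in finite type.

We prove that finite type implies the solvability of \eqref{1.1} exactly when $n\le3$. Write $p_\delta$ for the point at distance $\delta$ from $p$ on the inner normal.

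\begin{Thm}\label{t1.1}
For every $n\ge4$ there are a smooth domain $\Om\subset\subset\C^n$ defined by a plurisubharmonic polynomial, a point $p\in b\Om$ of finite type, and $\kappa>0$, with the following properties. The boundary is strongly pseudoconvex away from $p$. For every neighborhood $U$ of $p$ there are $C,\delta_0>0$ such that every $F\in\mathcal O(\Om\cap U)$ satisfies
\begin{equation}\label{1.3}
|F(p_\delta)-F(p_{\delta'})|\le C\delta^\kappa\sup_{\Om\cap U}|F|,\qquad 0<\delta'<\delta<\delta_0.
\end{equation}
In particular there is no peak function at $p$, even locally, and $\Om$ is not complete for the Carath\'eodory distance.
\end{Thm}

\begin{Thm}\label{t1.2}
Let $\Om\subset\subset\C^3$ be a smooth pseudoconvex domain and let $p\in b\Om$ be of finite type. Then \eqref{1.1} has a solution which is H\"older continuous on $\bar\Om$.
\end{Thm}

Thus smooth bounded pseudoconvex domains of finite type in $\C^3$ are Carath\'eodory complete. The change between $n=3$ and $n=4$ has an algebraic cause. For an ideal $\mathfrak a\subset\mathcal O_p$ put $\ord_\gamma\mathfrak a=\min_{g\in\mathfrak a}\ord(g\circ\gamma)$. We say that \emph{the contact at $p$ is given by an ideal} if, for some $\mathfrak a$ and some integer $e\ge1$,
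\begin{equation}\label{1.4}
e\,\ord(r\circ\gamma)=\ord_\gamma\mathfrak a\quad\text{for every arc $\gamma$ at $p$}.
\end{equation}

\begin{Thm}\label{t1.3}
Let $\Om\subset\subset\C^n$, $n\ge2$, be a smooth pseudoconvex domain and let $p\in b\Om$ satisfy \eqref{1.2} and \eqref{1.4}. Then \eqref{1.1} has a solution which is H\"older continuous on $\bar\Om$.
\end{Thm}

For $n=3$ the order of contact defines a nef divisor over a smooth surface germ. Such a divisor has no base points, and \eqref{1.4} follows. In one more dimension, all multiples of a nef divisor may have a common base point, as in Zariski's example \cite{Z62}. Theorem~\ref{t1.1} is obtained by placing a polynomial of Kohn-Nirenberg type on a base locus of this kind.

Sections~\ref{s2} and \ref{s3} contain the counterexample. Sections~\ref{s4} and \ref{s5}, which are independent of them and have their own notation, contain the positive results. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, and $a\sim b$ if also $b\lesssim a$.

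\section{A plurisubharmonic polynomial with a base locus}\label{s2}
Let $z=(x,y,t)\in\C^3$. We set
\[
s=x^6-y^6,\qquad \theta=\frac{|x|^2(|x|^2-|y|^2)^5}{|s|^2},\qquad b=\frac{1-(1-\theta^{13})^3}{x^{13}}.
\]
On compact subsets of $\C^2\setminus\{0\}$ we have $\big||x|^2-|y|^2\big|\lesssim|s|$. Hence the derivatives of order $j\le2$ of $\theta$ and of $\theta/x$ are $O(|s|^{3-j})$ there. Since $b=(\theta/x)^{13}(3-3\theta^{13}+\theta^{26})$, the function $b$, extended by $0$ on $\{s=0\}$, is $C^2$ on $\C^2\setminus\{0\}$. Moreover $|s|^{78}b$ is a polynomial in $x,y,\bar x,\bar y$.

Near $\{y=0\}$ the function $\theta$ is real analytic and equals $1+O(|y|^2)$, so that $b=x^{-13}+O(|y|^6)$. Altogether, on compact subsets of $\C^2\setminus\{0\}$,
\begin{equation}\label{2.1}
|\bar\partial b|\lesssim|s||y|^5,\qquad|\partial\bar\partial b|\lesssim|y|^4.
\end{equation}
We fix $k=156$ and $D=6k+1$, and define
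\begin{equation}\label{2.2}
u=s^k(y-t^{14}b),\qquad V=\big(s^{k-1}t^5y\,z,\ t^{6k}z\big)\in\C^3\times\C^3.
\end{equation}
The map $V$ is holomorphic. The function $u$ is $C^2$ on $\C^3$, because $s^kb$ is homogeneous of degree greater than $2$. Both are multiplied by $\lambda^D$ when $z$ is multiplied by $\lambda\in\C$. Since $2k=4\cdot78$, the functions $|u|^2$ and $u^3\bar u$ are polynomials in $z,\bar z$.

We first check that $V$ controls the failure of $u$ to be holomorphic. Subscripts $\zeta,\bar\zeta$ denote derivatives at $\zeta=0$ along a line $\zeta\mapsto z+\zeta\xi$.

\begin{Lem}\label{l2.1}
Uniformly in $z,\xi\in\C^3$, we have $|u_{\bar\zeta}|\lesssim|V_\zeta|$ and $|u||u_{\zeta\bar\zeta}|\lesssim|V_\zeta|^2$.
\end{Lem}
\begin{proof}
By homogeneity we may take $|z|=|\xi|=1$. Let $g$ be a holomorphic homogeneous polynomial of degree $6k$, and let $\eta=(gz)_\zeta=g\xi+dg(\xi)z$. Euler's identity gives $dg(\eta)=Dg\,dg(\xi)$. So, where $g\ne0$,
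\[
|g|\le|\eta|+|dg(\xi)|\le\big(1+|dg|/|g|\big)|\eta|.
\]
If $|t|\ge\frac12$, the choice $g=t^{6k}$ gives $|V_\zeta|\gtrsim1$, which suffices. If $|t|\le\frac12$, we choose $g=s^{k-1}t^5y$. Then $|dg|/|g|\lesssim|sty|^{-1}$, and so
\[
|V_\zeta|\gtrsim|s|^k|t|^6|y|^2.
\]
In this region $(x,y)$ stays in a compact subset of $\C^2\setminus\{0\}$. From $u_{\bar\zeta}=-s^kt^{14}b_{\bar\zeta}$ and \eqref{2.1} we get
\[
|u|\lesssim|s|^k,\qquad|u_{\bar\zeta}|\lesssim|s|^{k+1}|t|^{14}|y|^5,\qquad|u_{\zeta\bar\zeta}|\lesssim|s|^k|t|^{13}|y|^4.
\]
Both inequalities follow.
\end{proof}

\begin{Pro}\label{p2.2}
Let $W=(u,AV)$ with $A>0$ large. Then
\begin{equation}\label{2.3}
P=|W|^4+\tfrac76\Re(u^3\bar u)
\end{equation}
is a plurisubharmonic polynomial on $\C^3$, homogeneous of degree $4D$. There is a point $z_0=(x_0,y_0,0)$ with $P(z_0)=-1$.
\end{Pro}
\begin{proof}
We already know that $P$ is a homogeneous polynomial. It equals $\Psi\circ W$, where, for $Z=(Z_0,Z')\in\C\times\C^6$,
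\[
\Psi(Z)=\tfrac18|Z|^4+\tfrac78\big(2|Z_0Z'|^2+|Z'|^4\big)+\tfrac76\big(\tfrac34|Z_0|^4+\Re(Z_0^3\bar Z_0)\big).
\]
The second and third terms are plurisubharmonic. Hence the Levi form of $\Psi$ is at least $\frac14|Z|^2\,\mathrm{Id}$. The second derivatives of $\Psi$ are $O(|Z|^2)$, and $|\partial\Psi/\partial Z_0|\lesssim|Z|^2|Z_0|$. As $V$ is holomorphic, the chain rule gives, with an absolute constant $C$,
\[
P_{\zeta\bar\zeta}\ge|W|^2\Big(\tfrac14|W_\zeta|^2-C|W_\zeta||u_{\bar\zeta}|-C|u||u_{\zeta\bar\zeta}|\Big).
\]
Since $|V_\zeta|\le|W_\zeta|/A$, Lemma~\ref{l2.1} shows that this is non-negative for large $A$.

On $\{t=0\}$ we have $V=0$, and $u=s^ky$ takes every complex value. Where $u$ is purely imaginary, $P=-\frac16|u|^4$. This gives $z_0$.
\end{proof}

From now on $A$ is fixed. The next statement says, in quantitative form, that a non-constant holomorphic homogeneous polynomial bounded on $\{|W|\le1\}$ vanishes on $\{t=0\}$.

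\begin{Pro}\label{p2.3}
There is a constant $C$ with the following property. Let $0<h<\frac14$ and $m\ge1$. Let $f$ be a holomorphic homogeneous polynomial of degree $mD$ with $|f|\le1$ on $\{|W|\le1,\ |z|\le1/h\}$. Then
\[
|f(x,y,0)|\le C^mh\quad\text{for }|(x,y)|\le1.
\]
\end{Pro}
\begin{proof}
Constants $C$ may change, but do not depend on $m$, $h$ or $f$. By homogeneity, $|f|\le\max(|W|,h^D|z|^D)^m$. We work on $\{x=1\}$, where $s=1-y^6$, and let $\omega$ run over the sixth roots of unity. From \eqref{2.2} and $b=1+O(|y|^6)$ we obtain
\begin{equation}\label{2.4}
\begin{cases}
|f|\le C^mh^{5km}&\text{if }|y-\omega|\le h^5,\ |t|\le h,\\
|f|\le C^mh^{15m}&\text{if }|y-t^{14}|\le h^{15},\ |t|\le h.
\end{cases}
\end{equation}
Write $f(1,y,t)=\sum f_j(y)t^j$ and $G_j=f_j/(s^{km}y^m)$. The denominator has degree $mD$, so $G_j=O(y^{-j})$ at infinity. By \eqref{2.4} and Cauchy's inequalities, $|G_j|\le C^mh^{-j}$ on the six circles $|y-\omega|=h^5$. Also $|G_0|\le C^m$ on the circle $|y|=h^{15}$. Cauchy's formula in the exterior of these seven circles yields
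\begin{equation}\label{2.5}
|G_0(y)-G_0(\infty)|\le C^mh^5\quad\text{for }|y|=\tfrac12.
\end{equation}

Near $y=t=0$ we expand
\[
s^{2-km}f(1,y,t)=\sum_{i,j}c_{ij}(y-t^{14})^it^j.
\]
The second line of \eqref{2.4} gives $|c_{m-1,14}|\le C^mh$. Reading off the coefficient of $y^{m-1}t^{14}$, we find
\[
\operatorname{Res}_{y=0}(s^2G_{14})=c_{m-1,14}-m\,c_{m,0}.
\]
Now $s^2G_{14}=O(y^{-2})$ at infinity, so its residues add up to zero. Its residue at each $\omega$ is at most $C^mh^5h^{10}h^{-14}=C^mh$ in modulus. Hence $|c_{m,0}|\le C^mh$.

On the other hand, $c_{m,0}$ is the mean value of $s^2G_0$ on $|y|=\frac12$, and the mean value of $s^2$ is $1$. By \eqref{2.5} we get $|G_0(\infty)|\le C^mh$, and then $|G_0|\le C^mh$ on $|y|=\frac12$. So $|f_0|\le C^mh$ on this circle. As $\deg f_0\le mD$, the sum of the moduli of its coefficients is at most $C^mh$.
\end{proof}

\section{Non-existence of peak functions - Proof of Theorem~\ref{t1.1}}\label{s3}
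Put $d=4D$. In $\C^4$, with coordinates $(z,w)$, we take $p=0$ and $\Om=\{r<0\}$, where
\begin{equation}\label{3.1}
r=\Re w+P(z)+|w|^2(1+|z|^2)+|z|^{d+2}.
\end{equation}
This polynomial tends to $+\infty$ at infinity. It is plurisubharmonic, and strictly so away from $0$. For the dilations $T_\lambda(z,w)=(\lambda z,\lambda^dw)$, $\lambda>0$, we have
\begin{equation}\label{3.2}
\lambda^{-d}\,r\circ T_\lambda=\Re w+P(z)+\lambda^d|w|^2(1+\lambda^2|z|^2)+\lambda^2|z|^{d+2}.
\end{equation}
Away from $0$, the right side has positive derivative in $\lambda$. Thus $dr\ne0$ on $\{r=0\}\setminus\{0\}$, and clearly $dr(0)\ne0$. Also, as $\lambda$ decreases to $0$, the sets $T_\lambda^{-1}\Om$ increase to the connected set $\{\Re w+P<0\}$. Since $T_\lambda\Om\subset\Om$ for $\lambda\le1$, it follows that $\Om$ is connected.

Along an arc at $0$, the function $\Re w+P$ is subharmonic and vanishes at the center. So the circular means of $r$ dominate those of $|w|^2+|z|^{d+2}$, and \eqref{1.2} holds with $T=d+2$. Note that $p_\delta=(0,-\delta)$.

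Let $F\in\mathcal O(\Om\cap U)$ with $|F|\le1$. With $z_0$ from Proposition~\ref{p2.2}, we set
\[
H_\lambda(\zeta,w)=F\circ T_\lambda(\zeta z_0,w),\qquad K=\big([0,2]\times\{-1\}\big)\cup\big(\{2\}\times\{|w|=1\}\big).
\]
The compact set $K$ lies in the connected open set $G=\{(\zeta,w):\Re w+P(\zeta z_0)<0\}$. In this section, constants and thresholds do not depend on $F$.

\begin{Lem}\label{l3.1}
There is $0<\kappa<\frac12$, independent of $U$, such that $|\partial_\zeta H_\lambda|\lesssim\lambda^{2\kappa d}$ on $K$ for small $\lambda$.
\end{Lem}
\begin{proof}
Let $h=\lambda^{1/(d+2)}$ and $B=\{|W|\le1,\ |z|\le1/h\}$. This set is balanced. For $z\in B$ we have $P(z/2)<\frac14$, $\lambda^2|z|^{d+2}\le\lambda$ and $\lambda|z|\le\lambda/h$. By \eqref{3.2}, for small $\lambda$,
\[
T_\lambda(z/2,w)\in\Om\cap U\quad\text{if }z\in B,\ |w+1|\le\tfrac12.
\]
For such $w$, expand $F\circ T_\lambda(z/2,w)=\sum_mF_m(z)$ in homogeneous polynomials. Then $|F_m|\le1$ on $B$. Proposition~\ref{p2.3}, applied to $F_m^D$, gives
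\[
|F_m(x,y,0)|\le C^mh^{1/D}|(x,y)|^m,\qquad m\ge1.
\]
Summing and using Cauchy's inequality, we get $|\partial_\zeta H_\lambda|\lesssim h^{1/D}$ on a fixed ball about $(0,-1)$.

Choose a domain $G'\subset\subset G$ containing $K$. By \eqref{3.2}, for small $\lambda$ the function $H_\lambda$ is holomorphic and bounded by $1$ on a fixed neighborhood of $\bar G'$. So $\partial_\zeta H_\lambda$ is uniformly bounded on $G'$. The three circles theorem along a finite chain of balls now bounds it on $K$ by a constant times a fixed positive power of $h$.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{t1.1}]
For small $\delta_0$, the function
\[
g(w)=F(2|w|^{1/d}z_0,w)
\]
is defined and bounded by $1$ on the \emph{whole} punctured disc $0<|w|<2\delta_0$. This is where $P(z_0)<0$ is used. We apply Lemma~\ref{l3.1} on the circle in $K$ with $\lambda=|w|^{1/d}$, and on the segment in $K$ with $\lambda=\delta^{1/d}$. This gives
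\begin{equation}\label{3.3}
|\partial g/\partial\bar w|\lesssim|w|^{2\kappa-1},\qquad|g(-\delta)-F(p_\delta)|\lesssim\delta^{2\kappa}.
\end{equation}
Thus $\partial g/\partial\bar w$ is bounded in $L^{2/(1-\kappa)}$, and its Cauchy transform $g_1$ is bounded in $C^\kappa$. The difference $g-g_1$ is bounded and holomorphic on the punctured disc, so it extends across $0$. Hence $g$ is bounded in $C^\kappa$ on $\{|w|\le\delta_0\}$. Together with \eqref{3.3}, this proves \eqref{1.3}.

Suppose that $|F|<1$ on $\Om\cap U$ and $F(p_{\delta'})\to1$ as $\delta'\to0$. Then \eqref{1.3} gives $|F(p_\delta)^j-1|\le C\delta^\kappa$ for all $j\ge1$. This is false for large $j$ once $C\delta^\kappa<1$. So there is no local peak function. Next, apply \eqref{1.3} to all holomorphic maps of $\Om$ into the unit disc which vanish at $p_{\delta'}$. We see that $(p_{1/j})$ is a Cauchy sequence for the Carath\'eodory distance, and it has no limit in $\Om$.

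For $n>4$ we add $|z''|^2$, $z''\in\C^{n-4}$, to \eqref{3.1}, and let $T_\lambda$ multiply $z''$ by $\lambda^{d/2}$. The geometric properties are checked in the same way, and \eqref{1.3} follows by restriction to $\{z''=0\}$.
\end{proof}

\section{The order of contact in dimension three}\label{s4}
Let $p\in b\Om$ satisfy \eqref{1.2}; for the moment $n\ge2$ is arbitrary. We choose holomorphic coordinates $(z,w)\in\C^{n-1}\times\C$ centered at $p$, taking for $w$ twice the holomorphic part of the Taylor polynomial of $r$ of degree $T$. Then
\begin{equation}\label{4.1}
r=\Re w+\phi(z)+O\big(|z|^{T+1}+|z||w|+|w|^2\big),
\end{equation}
where $\phi$ is a real polynomial without pluriharmonic terms. For arcs $\gamma$ in $\{w=0\}$,
\begin{equation}\label{4.2}
\ord(\phi\circ\gamma)=\ord(r\circ\gamma)\le T\ord\gamma.
\end{equation}
The polynomial $\phi$ need not be plurisubharmonic, but its rescaled limits are.

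\begin{Lem}\label{l4.1}
Let $\gamma_j$ be holomorphic maps of a disc into $\C^{n-1}$, and let $\delta_j\to0$ be positive numbers with $\sup|\gamma_j|^T\lesssim\delta_j$. If $\phi\circ\gamma_j/\delta_j\to v$ locally uniformly, then $v$ is subharmonic.
\end{Lem}
\begin{proof}
By \eqref{4.1}, $v_j=r(\gamma_j,0)/\delta_j$ also tends to $v$. Pseudoconvexity gives
\[
\partial\bar\partial r(\xi,\bar\xi)\ge-C\big(|r||\xi|^2+|\partial r(\xi)||\xi|\big)
\]
near $p$. On a smaller disc $\gamma_j'\to0$ uniformly, so $(v_j)_{\zeta\bar\zeta}\ge-\epsilon_j(1+|(v_j)_\zeta|)$ with $\epsilon_j\to0$. Hence $(v_j+\epsilon_jv_j^2)_{\zeta\bar\zeta}\ge-3\epsilon_j$ for large $j$, and we pass to the limit.
\end{proof}

\begin{Thm}\label{t4.2}
If $n=3$, then \eqref{1.2} implies \eqref{1.4}, with $e=1$.
\end{Thm}
\begin{proof}
Let $\pi:S\to\C^2$ be a composition of point blow-ups over $0$. For an exceptional curve $E$, let $v_E$ and $\mu_E$ be the vanishing orders of $\phi\circ\pi$ and of $\pi$ along $E$. Testing \eqref{4.2} on arcs transversal to $E$ gives
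\begin{equation}\label{4.3}
v_E\le T\mu_E.
\end{equation}
We put $D_S=\sum v_EE$.

\emph{Step 1: $D_S\cdot E\le0$ for every $E$.} Take local coordinates with $E=\{x=0\}$. The limit
\[
Q(x,y)=\lim_{\epsilon\to0^+}\epsilon^{-v_E}\phi\circ\pi(\epsilon x,y)
\]
defines a non-zero function on the normal bundle of $E$. It is plurisubharmonic by \eqref{4.3} and Lemma~\ref{l4.1}. Write $\max_\vartheta Q(e^{i\vartheta}x,y)=|x|^{v_E}m(y)$. By the maximum principle, $m\ge0$, and $m(y)=0$ only if $Q(\cdot,y)\equiv0$. Substituting $x=e^{h(y)/v_E}$, we see that $|e^h|m$ is subharmonic for every holomorphic $h$. So $\log m$ is subharmonic.

Since $|x|m^{1/v_E}$ is a singular metric on the normal bundle, the Riesz measure of $\log m$ has total mass $-v_E\,E\cdot E$. Where $E$ meets another exceptional curve $E'=\{y=0\}$, we have $m=O(|y|^{v_{E'}})$. The measure therefore has an atom of mass at least $v_{E'}$ there. This proves the claim.

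\emph{Step 2: $D_S$ stabilizes.} For $a=0$, or for a point $a$ of the exceptional set of some $S$, put
\[
\ell(a)=\ord_a(\phi\circ\pi)-\sum_{E\ni a}v_E.
\]
This is a non-negative integer. When $a$ is blown up to a curve $E_a$, the new divisor is the pull-back of the old one plus $\ell(a)E_a$. Write $a'\to a$ if $a'$ lies on $E_a$ or on one of its strict transforms. Then $D_S\cdot E_a=-\ell(a)+\sum\ell(a')$, the sum being over the centers $a'\to a$ blown up in $S$. As $S$ is arbitrary, Step~1 gives the proximity inequalities
\begin{equation}\label{4.4}
\sum_{a'\to a}\ell(a')\le\ell(a).
\end{equation}
So the infinitely near points with $\ell>0$ form a locally finite tree.

Suppose this tree has an infinite branch $a_0,a_1,\dots$. By \eqref{4.4}, $\ell(a_j)$ is constant for $j\ge j_0$. For such $j$, the only point of the branch with $a_i\to a_j$ is $a_{j+1}$. For each $j<j_0$ there are finitely many such points. Hence, for large $i$, the point $a_i$ lies on no exceptional curve but $E_{a_{i-1}}$. Then $\mu_{E_{a_i}}=\mu_{E_{a_{i-1}}}$ and $v_{E_{a_i}}\ge v_{E_{a_{i-1}}}+1$, which contradicts \eqref{4.3}. So the tree is finite. Let $S$ be obtained by blowing up all its points.

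\emph{Step 3: the ideal.} On a resolution of a rational, in particular smooth, surface germ, a line bundle of non-negative degree on all exceptional curves is generated by its sections \cite[Theorem~12.1]{Li69}. So there is an ideal $\mathfrak b\subset\mathcal O_{\C^2,0}$ whose pull-back is $\mathcal O_S(-D_S)$. This remains true after further blow-ups, since $\ell=0$ at all their centers.

Given an arc $\gamma$ in $\C^2$, we blow up until its lift is centered at a point $a$ lying on a single exceptional curve $E=\{x=0\}$. Take coordinates centered at $a$. As $\ell(a)=0$, we have $\phi\circ\pi=Q(x,0)+o(|x|^{v_E})$ at $a$, with $Q(\cdot,0)\not\equiv0$. Hence
\[
\ord(\phi\circ\gamma)=v_E\ord(x\circ\gamma)=\ord_\gamma\mathfrak b.
\]
Finally, along an arc in $\C^3$ the leading terms of $\Re w$ and $\phi$ cannot cancel, because the first is harmonic and the second is divisible by $\zeta\bar\zeta$. The remainder in \eqref{4.1} has higher order than one of them, by \eqref{4.2}. So \eqref{1.4} holds for $\mathfrak a=(w,\mathfrak b)$.
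\end{proof}

\section{H\"older peak functions - Proof of Theorems~\ref{t1.2} and \ref{t1.3}}\label{s5}
By Theorem~\ref{t4.2}, it is enough to prove Theorem~\ref{t1.3}. As in \cite{BF78,DH94,Y94}, we pass to a homogeneous model, bump it, and find a peak function on the bumped model. The difference is that our model lives on a possibly singular cone determined by $\mathfrak a$.

We keep the coordinates \eqref{4.1}. By \eqref{1.2} and \eqref{1.4}, the restriction of $\mathfrak a$ to $\{w=0\}$ contains a power of the maximal ideal. So it has polynomial generators $g=(g_1,\dots,g_l)$ whose only common zero in $\C^{n-1}$ is $0$, and
\begin{equation}\label{5.1}
e\,\ord(\phi\circ\gamma)=\ord(g\circ\gamma)\quad\text{for every arc $\gamma$ at }0\in\C^{n-1}.
\end{equation}

For $M\ge1$ let $\mathcal Y_M$ be the closure of $\{(z,\tau,g(z)/\tau^{eM}):\tau\ne0\}$. We apply the semistable reduction theorem \cite[Chapter~II]{KKMS} to $\tau:\mathcal Y_1\to\C$. It gives an integer $M$, a smooth variety $\widetilde{\mathcal X}$ and a proper morphism $\widetilde{\mathcal X}\to\mathcal Y_M$, which is an isomorphism over $\tau\ne0$, such that $\widetilde X=\{\tau=0\}\subset\widetilde{\mathcal X}$ is a reduced divisor with simple normal crossings. Let $\mathcal X$ be the normalization of $\mathcal Y_M$. The induced map $\widetilde{\mathcal X}\to\mathcal X$ is proper and onto. Its fibers are connected by Zariski's main theorem.

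The coordinate ring of $\mathcal X$ is a finitely generated subring of $\C[z,\tau,\tau^{-1}]$, graded by the power of $\tau$. It contains each $z_j/\tau$, since $z$ vanishes on the reduced divisor $\widetilde X$. So it is generated by $\tau$ and by elements $f_i(z)/\tau^{a_i}$, $1\le i\le N$, with $a_i\ge1$. We include the $z_j/\tau$ and the $g_j/\tau^{eM}$ among them. On $\C^N$ we write
\[
\lambda\cdot Z=(\lambda^{a_1}Z_1,\dots,\lambda^{a_N}Z_N),\qquad\|Z\|=\max_i|Z_i|^{1/a_i}.
\]
A function $\psi$ is called homogeneous of degree $M$ if $\psi(\lambda\cdot Z)=\lambda^M\psi(Z)$ for $\lambda>0$.

With this notation, $\mathcal X$ is the closure of $\{(\tau^{-1}\cdot f(z),\tau):\tau\ne0\}$ in $\C^N\times\C$. Its fiber $X\subset\C^N$ over $\tau=0$ is an algebraic set invariant under $Z\mapsto\lambda\cdot Z$, $\lambda\in\C^*$. Since $\mathcal X\to\mathcal Y_M$ is finite, the choice $\tau^{eM}=|g(z)|$ shows that
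\begin{equation}\label{5.2}
\|f(z)\|^{eM}\sim|g(z)|\quad\text{near }0.
\end{equation}

\begin{Pro}\label{p5.1}
We have $|z|^T\lesssim\|f(z)\|^M$ near $0$. The function $\phi(z)/\tau^M$ extends continuously from $\mathcal X\cap\{\tau>0\}$ to $\mathcal X\cap\{\tau\ge0\}$. Its value $\phi_0$ on $X$ has these properties.
\begin{enumerate}
\item[(i)] It is homogeneous of degree $M$ and subharmonic on every holomorphic disc in $X$.
\item[(ii)] $X$ is a finite union of smooth locally closed algebraic sets $X_\nu$ on which $\phi_0$ is real analytic.
\item[(iii)] It is not harmonic on any non-constant holomorphic disc in any $X_\nu$.
\end{enumerate}
\end{Pro}
\begin{proof}
Near a point of $\widetilde X$ take coordinates $(x,y)$, centered there, with $\tau=x_1\cdots x_k$. Apply \eqref{5.1} and \eqref{4.2} to arcs transversal to $\{x_i=0\}$. We find that $\phi$ and each $z_j^T$ vanish to order at least $M$ along every $\{x_i=0\}$. So $|z|^T\lesssim|\tau|^M$ locally on $\widetilde{\mathcal X}$, and hence locally on $\mathcal X$. The choice $\tau=\|f(z)\|$ gives the first assertion. Moreover
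\[
\phi=Q(x,y)+O(|x||\tau|^M),\qquad Q=\sum_{\alpha_i+\beta_i=M\text{ for all }i}c_{\alpha\beta}(y)\,x^\alpha\bar x^\beta,
\]
with real analytic $c_{\alpha\beta}$. By Lemma~\ref{l4.1}, $Q=\lim_{\epsilon\to0^+}\epsilon^{-kM}\phi(z(\epsilon x,y))$ is plurisubharmonic.

For fixed $y$, the function $Q$ is bounded on $\{x_1\cdots x_k=1\}\cong(\C^*)^{k-1}$, and so is constant there. When $\tau>0$ we therefore have
\[
Q(x,y)/\tau^M=Q(x_1/|x_1|,\dots,x_k/|x_k|,y)=Q(1,\dots,1,y).
\]
Thus $\phi/\tau^M$ has a limit from $\{\tau>0\}$ at every point of $\widetilde X$, and these limits define a continuous extension. It is real analytic on each open stratum of $\widetilde X$. It is plurisubharmonic on the smooth part of $\widetilde X$, hence by continuity on each component. So it is constant on the compact connected fibers of $\widetilde X\to X$. By properness it descends to a continuous function on $\mathcal X\cap\{\tau\ge0\}$.

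(i) Homogeneity holds because $(Z,\tau)$ and $(\lambda\cdot Z,\tau/\lambda)$ correspond to the same $z$. A germ of disc in $X$ lifts to a component of $\widetilde X$ after a substitution $\zeta\mapsto\zeta^j$. This gives subharmonicity.

(ii) Let $X'$ be an irreducible algebraic subset of $X$. By generic smoothness, over a Zariski open subset of $X'$ the map $\widetilde X\to X$ has local holomorphic sections with values in one stratum. We conclude by induction on the dimension.

(iii) Suppose the contrary. Then the hypersurface $\sigma:=\Re w+\phi_0=0$ of $X_\nu\times\C$ contains a germ of complex curve $\Delta$. We first replace $\Delta$ by an algebraic curve, using Segre varieties as in \cite{DF78}. The function $\sigma$ is semialgebraic and real analytic, so its local polarization $\sigma(a,\bar b)$ is holomorphic and algebraic. For a set $B$, put $B^\perp=\{a:\sigma(a,\bar b)=0\text{ for all }b\in B\}$. Then $\Delta\subset\Delta^{\perp\perp}\subset\Delta^\perp$. So $\Delta^{\perp\perp}$ lies in $\{\sigma=0\}$, has positive dimension, and is defined by algebraic functions. It therefore contains a piece of an algebraic curve.

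Projecting, we obtain an irreducible algebraic curve in $X$ on an open piece of which $\phi_0$ is harmonic. After finitely many points are removed, this curve is smooth, connected and contained in $X_\nu$. So $\phi_0$ is harmonic on all of it. Let $Z(\zeta)$ parametrize one of its branches at infinity, and let $c>0$ be the largest of the ratios $(\text{order of the pole of }Z_i)/a_i$. As $R\to+\infty$, $R^{-c}\cdot Z(R\zeta)$ tends to $\zeta^c\cdot Z^0$ for some $Z^0\in X\setminus\{0\}$. By homogeneity and continuity, $\zeta\mapsto\phi_0(\zeta\cdot Z^0)$ is harmonic on $\C^*$.

Now take an arc in $\mathcal X$ centered at $(Z^0,0)$ and not contained in $\{\tau=0\}$. We parametrize it so that $\tau=\zeta^j$, and call $\gamma$ its $z$-component. Then $\zeta^{-j}\cdot f(\gamma(\zeta))\to Z^0$. By \eqref{5.1} and \eqref{5.2}, $\ord(\phi\circ\gamma)=jM$. The leading term of $\phi\circ\gamma$ is
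\[
\lim_{\epsilon\to0^+}\epsilon^{-jM}\phi(\gamma(\epsilon\zeta))=\phi_0(\zeta^j\cdot Z^0).
\]
It is a non-zero polynomial divisible by $\zeta\bar\zeta$, so it is not harmonic. This is a contradiction.
\end{proof}

To bump the model we use three known facts. A compact set is \emph{B-regular} if every continuous function on it is a uniform limit of functions which are smooth and plurisubharmonic near it.
\begin{enumerate}
\item[(a)] A real analytic pseudoconvex hypersurface without complex curves is of finite type, and its small compact subsets are B-regular \cite{DF78,C84,S87,D93}.
\item[(b)] A compact set which is a countable union of B-regular compact sets is B-regular \cite{S87}.
\item[(c)] A continuous function on a closed analytic subset of a polydisc, subharmonic on all holomorphic discs in that subset, is the restriction of a plurisubharmonic function on the polydisc (\cite{FN80} locally, \cite{Co91} globally).
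\end{enumerate}

\begin{Pro}\label{p5.2}
There are $\epsilon>0$ and a continuous plurisubharmonic function $\psi$ on $\C^N$, homogeneous of degree $M$, such that
\begin{equation}\label{5.3}
\phi(z)\ge\psi(f(z))+4\epsilon\|f(z)\|^M\quad\text{near }0.
\end{equation}
\end{Pro}
\begin{proof}
It suffices to achieve $\psi<\phi_0$ on $X\setminus\{0\}$. Indeed, put $\tau=\|f(z)\|$. As $z\to0$, the limit values of $(\phi-\psi\circ f)/\tau^M$ are values of $\phi_0-\psi$ on the compact set $X\cap\{\|Z\|=1\}$.

Consider
\[
\Sigma=\{(Z,\omega)\in X\times\C:\ \|Z\|\le3,\ \log|\omega|+\phi_0(Z)=0\}.
\]
By Proposition~\ref{p5.1}, its part over $X_\nu$ lies in a hypersurface of $X_\nu\times\C$ as in (a), or in finitely many circles if $\dim X_\nu=0$. B-regularity of small compact sets passes from $X_\nu\times\C$ to $\C^{N+1}$ by local holomorphic retractions. So $\Sigma$ is B-regular by (b).

We approximate on $\Sigma$ a suitable continuous function of $Z$ and average over rotations of $\omega$. This gives a smooth plurisubharmonic function $\Lambda(Z,\log|\omega|)$ near $\Sigma$ such that $v(Z)=\Lambda(Z,-\phi_0(Z))$ satisfies, on $X$,
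\begin{equation}\label{5.4}
\begin{cases}
v<0&\text{if }\frac12\le\|Z\|\le2,\\
v>-\|Z\|^M&\text{if }\|Z\|=1,\\
v<-\|Z\|^M&\text{if }\|Z\|\in\{\frac12,2\}.
\end{cases}
\end{equation}
Let $C>0$ bound the derivative of $\Lambda$ in its last variable near $\Sigma$. We claim that $\phi_0+v/C$ is subharmonic on every disc $\gamma$ in $X\cap\{\|Z\|<3\}$. Let $a$ be a smooth subharmonic function close to $\phi_0\circ\gamma$. At a point $\zeta_0$, it agrees to second order with $\Re H+a_{\zeta\bar\zeta}(\zeta_0)|\zeta-\zeta_0|^2$ for some holomorphic $H$. As $\Lambda(\gamma,-\Re H)$ is subharmonic, we get $\Lambda(\gamma,-a)_{\zeta\bar\zeta}\ge-Ca_{\zeta\bar\zeta}$. The claim follows as $a\to\phi_0\circ\gamma$.

We extend $\phi_0+v/C$ by (c) and mollify. By Dini's theorem the mollifications converge uniformly on $X\cap\{\|Z\|\le2\}$. So there is a smooth plurisubharmonic $u$ near $\{\|Z\|\le2\}$ such that $C(u-\phi_0)$ satisfies \eqref{5.4}. Set
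\[
\psi_1(Z)=\max\big\{\lambda^{-M}u(\lambda\cdot Z):\ \tfrac12\le\lambda\|Z\|\le2\big\},\qquad Z\ne0.
\]
This function is continuous, homogeneous of degree $M$, and less than $\phi_0$ on $X\setminus\{0\}$. By \eqref{5.4}, the maximum is not attained at an endpoint when $Z$ lies in some dilation invariant neighborhood $\mathcal N$ of $X\setminus\{0\}$. Locally on $\mathcal N$, $\psi_1$ is therefore the maximum of a $C^2$-bounded family of plurisubharmonic functions.

Let $\chi\ge0$ be a smooth dilation invariant function on $\C^N\setminus\{0\}$, supported in $\mathcal N$ and equal to $1$ near $X\setminus\{0\}$. Then $\chi\psi_1$ is plurisubharmonic near $X\setminus\{0\}$, and its Levi form is locally bounded below on $\C^N\setminus\{0\}$. Choose weighted homogeneous holomorphic polynomials $h_j$, of degrees $d_j\ge M$, which define $X$, and put
\[
\psi_2=\sum_{i,j}|h_j^{a_i}Z_i|^{M/(a_i(1+d_j))}.
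\]
This function is plurisubharmonic, homogeneous of degree $M$, and zero on $X$. The map $Z\mapsto h_j(Z)\cdot Z$ has Jacobian $(1+d_j)h_j^{a_1+\dots+a_N}$, and the exponents in $\psi_2$ lie in $(0,1)$. So the Levi form of $\psi_2$ has a locally uniform positive lower bound off $X$. By compactness and homogeneity, $\psi=\chi\psi_1+A\psi_2$ is plurisubharmonic on $\C^N\setminus\{0\}$ for large $A$. It extends continuously, hence plurisubharmonically, across $0$.
\end{proof}

We now give $w$ the weight $M$, and extend the notation $\lambda\cdot Y$, $\|Y\|$ to $Y=(Z,w)\in\C^{N+1}$. For $\eta>0$ let
\[
\mathcal C_\eta=\{(Z,w):\ \Re w+\psi(Z)+2\epsilon\|Z\|^M\le\eta|w|\}.
\]

\begin{Pro}\label{p5.3}
For some $\eta,\alpha>0$ there is a holomorphic function $q$ on the interior of $\mathcal C_\eta$, homogeneous of degree $\alpha$, with $\big|q(Y)-\|Y\|^\alpha\big|\le\frac12\|Y\|^\alpha$.
\end{Pro}
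\begin{proof}
By \cite[Theorem~4.4.4]{H90} there is an entire function $\Phi$ with $\Phi(0)=1$ and
\[
\int_{\C^N}|\Phi|^2e^{-2\psi}(1+|Z|^2)^{-3N}dV<\infty.
\]
The oscillation of $\psi$ on the unit ball about $Z$ is $o(\|Z\|^M)$ as $Z\to\infty$. So the mean value inequality gives $|\Phi|\lesssim e^{\psi_\epsilon}$, where $\psi_\epsilon=\psi+\epsilon\|Z\|^M$. Thus
\[
K(Z,w)=\int_0^\infty e^{\lambda w}\,\Phi(\lambda^{1/M}\cdot Z)\,d\lambda
\]
is holomorphic on $\mathcal U_1=\{\Re w+\psi_\epsilon(Z)<0\}$.

Expand $\Phi=\sum\Phi_j$ in weighted homogeneous polynomials. Cauchy's inequalities and Stirling's formula give $\Gamma(1+j/M)|\Phi_j(Z)|\le C^{j+1}\|Z\|^j$. For large $C_0$, the series
\[
\sum_j\Gamma(1+j/M)\,\Phi_j(Z)\,(-w)^{-1-j/M}
\]
therefore converges on $\mathcal U_2=\{|w|>C_0\|Z\|^M,\ w\notin[0,\infty)\}$. We also require $|\psi_\epsilon|\le\frac12C_0\|Z\|^M$. Then the $w$-slices of $\mathcal U_1\cap\mathcal U_2$ are connected. The series equals $K$ for large negative $w$, by termwise integration. So $K$ extends holomorphically to $\mathcal U_1\cup\mathcal U_2$. It is homogeneous of degree $-M$, and $K(0,-1)=1$.

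Take $\eta<\min(\frac12,\epsilon/C_0)$. A non-zero point of $\mathcal C_\eta$ lies in $\mathcal U_1$ if $|w|\le C_0\|Z\|^M$, and in $\mathcal U_2$ otherwise. The translation $w\mapsto w-1$ sends $\mathcal C_\eta$ onto a closed subset of $\C^{N+1}$ contained in $\mathcal C_\eta\setminus\{0\}$. Hence $H(Z,w)=K(Z,w-1)$ is holomorphic near $\mathcal C_\eta$, and on $\mathcal C_\eta$
\[
|H(Y)-1|\lesssim\|Y\|,\qquad|H(Y)|\lesssim(1+\|Y\|)^{-M}.
\]
We conclude with a continuous form of Bishop's summation \cite{B59}. For $0<\alpha<\frac12$ let
\[
q(Y)=\alpha\int_0^\infty\big(1-H(\lambda\cdot Y)\big)\lambda^{-1-\alpha}\,d\lambda.
\]
This function is holomorphic in the interior of $\mathcal C_\eta$ and homogeneous of degree $\alpha$. Splitting the integral at $\lambda=1$ gives $|q(Y)-1|\le C\alpha$ for $\|Y\|=1$, with $C$ independent of $\alpha$. It remains to take $\alpha$ small.
\end{proof}

\begin{proof}[End of proof of Theorem~\ref{t1.3}]
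Let $\iota(z,w)=(f(z),w)$. We combine \eqref{4.1}, \eqref{5.3} and $|z|^T\lesssim\|f\|^M$. For a small neighborhood $U$ of $p$, they show that $\iota$ maps $(\bar\Om\cap U)\setminus\{p\}$ into
\[
\{Y\ne0:\ \Re w+\psi(Z)+3\epsilon\|Z\|^M\le\tfrac\eta2|w|\}.
\]
This cone meets $\{\|Y\|=1\}$ in a compact subset of the interior of $\mathcal C_\eta$. So $\tilde q=q\circ\iota$ is holomorphic near $(\bar\Om\cap U)\setminus\{p\}$ and has positive real part.

The quantity $\|\iota\|$ lies between two positive powers of the distance $\delta$ to $p$. By homogeneity, $|\tilde q|\lesssim\delta^\beta$ and $|\nabla\tilde q|\lesssim\delta^{-B}$ for some $\beta>0$, $B\ge1$. Given two points at small distance $t$, we use the first bound if one of them has $\delta\le t^{1/(2B)}$, and the second otherwise. Thus $\tilde q$, with $\tilde q(p)=0$, is H\"older continuous on $\bar\Om$ near $p$.

The passage to a global function is standard (cf.\ \cite{HS77}). Let $\chi\in C^\infty_c(U)$ be non-negative and equal to $1$ near $p$. The form $\bar\partial\chi/\tilde q$ is $\bar\partial$-closed and smooth on $\bar\Om$. By Kohn's theorem \cite{K73}, it equals $\bar\partial v$ for some $v\in C^1(\bar\Om)$. The function
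\[
G=\chi/\tilde q-v+\sup|v|+1
\]
is holomorphic in $\Om$ and $C^1$ on $\bar\Om\setminus\{p\}$, and $\Re G\ge1$. Near $p$,
\[
\frac1G=\frac{\tilde q}{1+\tilde q\,(\sup|v|+1-v)}
\]
is H\"older continuous and vanishes at $p$. So $F=e^{-1/G}$ is a H\"older continuous solution of \eqref{1.1}. This proves Theorem~\ref{t1.3}, and with it Theorem~\ref{t1.2}.
\end{proof}

\end{document}
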